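# Rational invariants of the centraliser of a nilpotent element and of its normaliser in a semisimple Lie algebra

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $e$ be a nilpotent element of a complex semisimple Lie algebra $\mathfrak g$. Moreau's formula $\operatorname{ind}\mathfrak n(\mathfrak g^e)+\dim\mathfrak z(\mathfrak g^e)=\operatorname{rk}\mathfrak g$ gives the transcendence degree of the field of coadjoint invariants of the normaliser of $\mathfrak g^e$. We lift it to an isomorphism of fields. After adjoining $\dim\mathfrak z(\mathfrak g^e)$ indeterminates, that field becomes $\mathbb C(\mathfrak h)^{Z_W(w)}$, where $w$ is attached to $e$ by the Kazhdan–Lusztig map. This follows from a Chevalley restriction theorem for $\mathfrak g^e$, valid for every $e$ once the initial form of the discriminant is inverted. We deduce that the field of coadjoint invariants of $G^e$ is always purely transcendental. The main step is a proof, in all types, of a transitivity property of affine Springer fibres conjectured by Z. Yun.

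## Introduction

The index of the Lie algebra of a complex algebraic group is the transcendence degree of the field of rational invariants of the coadjoint representation. For a semisimple group, Chevalley's restriction theorem describes the field itself. Our aim is to do the same for centralisers of nilpotent elements and for their normalisers.

Throughout, $\mathfrak g$ is a complex semisimple Lie algebra of rank $\ell$, with Killing form $\langle\,,\rangle$, Cartan subalgebra $\mathfrak h$ and Weyl group $W$. We take its group $G$ simply connected, which affects none of the fields of invariants. Fix a nilpotent element $e$, with centralisers $\mathfrak g^e$ and $G^e$, and put $X=(\mathfrak g^e)^*$. Let $\mathfrak z$ be the centre of $\mathfrak g^e$ and $m=\dim\mathfrak z$. Let $\mathfrak n$ and $N$ be the normalisers of $\mathfrak g^e$ in $\mathfrak g$ and $G$.

Kazhdan and Lusztig [KL2] attach to $e$ a conjugacy class of $W$, whose definition is recalled in Lemma 1. We fix $w$ in this class and write $Z$ for its centraliser in $W$.

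**Theorem 1.** *One has $\mathbb C(\mathfrak n^*)^N=\mathbb C(X)^N$, and $\mathbb C(X)^{G^e}$ is purely transcendental of degree $m$ over this field. With indeterminates $x_1,\dots,x_m$,*
$$\mathbb C(\mathfrak n^*)^N(x_1,\dots,x_m)\simeq\mathbb C(\mathfrak h)^Z .$$

For nonzero $P\in\mathbb C[\mathfrak g]^G$, let ${}^eP$ be the lowest homogeneous component of $y\mapsto P(e+y)$, and let $\operatorname{ord}_eP$ be its degree. It is a $G^e$-invariant polynomial on $\mathfrak g/[e,\mathfrak g]=X$; see [PPY].

Write $\mathfrak h=\bigoplus_{0<\theta\le1}\mathfrak h_\theta$, where $\mathfrak h_\theta=\ker(w-\exp 2\pi i\theta)$, and give weight $\theta$ to the coordinates on $\mathfrak h_\theta$. For nonzero $f\in\mathbb C[\mathfrak h]$, let $\operatorname{in}f$ be its component of lowest weight and $v(f)$ that weight. We write $\operatorname{in}P$ for $\operatorname{in}(P|_{\mathfrak h})$. Let $\Delta\in\mathbb C[\mathfrak g]^G$ be the discriminant, which restricts on $\mathfrak h$ to the product of all roots, and put
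$$\Omega=\{{}^e\Delta\ne0\}\subset X,\qquad \mathfrak h^\circ=\{\operatorname{in}\Delta\neq0\}\subset\mathfrak h .$$

**Theorem 2.** *There is a unique morphism $\kappa:\Omega\to\mathfrak h^\circ/Z$ such that ${}^eP=(\operatorname{in}P)\circ\kappa$ for all $P$. It is a geometric quotient by $G^e$. In particular*
$$S(\mathfrak g^e)^{G^e}[1/{}^e\Delta]\simeq\mathbb C[\mathfrak h]^Z[1/\operatorname{in}\Delta],$$
*and the field $\mathbb C(X)^{G^e}\simeq\mathbb C(\mathfrak h)^Z$ is generated by the ${}^eP$.*

**Theorem 3.** *The field $\mathbb C(X)^{G^e}$ is purely transcendental over $\mathbb C$. Hence $\mathbb C(\mathfrak n^*)^N$ is stably rational.*

Transcendence degrees in Theorem 1 give
$$\operatorname{ind}\mathfrak n=\operatorname{ind}(\mathfrak n,\mathfrak g^e)=\ell-m .$$
These are the two theorems of A. Moreau [Mo], conjectured by D. Panyushev [Pa]. Her argument relies on Elashvili's conjecture $\operatorname{ind}\mathfrak g^e=\ell$, for which see [Ya1], [dG] and [CM1]. All these proofs use the classification, and computer calculations in exceptional types. We do not use them: Section 2 obtains the three equalities uniformly, with the explicit open set $\Omega$.

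Beyond the index, Panyushev, Premet and Yakimova [PPY] proved that $S(\mathfrak g^e)^{\mathfrak g^e}$ is a polynomial algebra on initial forms ${}^eP$ in types $A$ and $C$ and in many other cases; see also [CM2]. Polynomiality fails in general [Ya2]. Theorems 2 and 3 show that, for the group $G^e$, its birational form holds without exception. To our knowledge no description of these fields for arbitrary $e$ was available. We do not decide whether $\mathbb C(\mathfrak n^*)^N$ is itself rational.

Section 1 studies arcs through $e$ and introduces a property $(T)$. Section 2 computes the indices and reduces Theorem 1 to Theorem 2. Section 3 proves Theorem 2 assuming $(T)$. This property is Conjecture 1.17 of Yun [Yu2], stated for convergent series. It is proved there for the classical types, for $G_2$ and for some further classes. Section 4 proves it in general, using a theorem of [Yu1]. Section 5 proves Theorem 3.

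## 1. Preliminary results

Complete $e$ to an $\mathfrak{sl}_2$-triple $(e,h,f)$. The following facts are due to Brylinski–Kostant and Tauvel; see [Pa, §§2 and 4] and [Mo, §1].

**Proposition 1.** *One has $\mathfrak n=\{x\mid[x,e]\in\mathfrak z\}=\mathfrak g^e\oplus[f,\mathfrak z]$ and $[\mathfrak n,e]=\mathfrak z$. The eigenvalues of $\operatorname{ad}h$ on $\mathfrak z$ are at least $2$. The eigenspace for $2$ is spanned by the components of $e$ in the simple ideals of $\mathfrak g$.*

Let $\mathcal O=\mathbb C\{t\}$ be the ring of convergent series, $F$ its fraction field and $\bar F$ the field of convergent Puiseux series. A dot denotes $d/dt$. Put $\nu=\operatorname{ord}_e\Delta$ and $r=|W|$.

A *lift* is an element $\gamma\in\mathfrak g(\mathcal O)$ with $\gamma(0)\in G\cdot e$. It is *generic* if $\operatorname{val}\Delta(\gamma)=\nu$. If $\gamma(0)=e$, let $\lambda_\gamma\in X$ be the restriction of $\langle\dot\gamma(0),\cdot\rangle$. Then
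$$P(\gamma)={}^eP(\lambda_\gamma)\,t^{\operatorname{ord}_eP}+\text{higher terms},\tag{1}$$
so $\gamma$ is generic exactly when $\lambda_\gamma\in\Omega$. A *family* $\gamma_u$ always means one holomorphic in $(u,t)$ near the origin.

With $\mathfrak h_0=\mathfrak h_1$, put
$$L_0=\bigoplus_{0\le\theta<1}t^\theta\mathfrak h_\theta\otimes\mathcal O,\qquad L_+=\bigoplus_{0<\theta\le1}t^\theta\mathfrak h_\theta\otimes\mathcal O,\qquad \mathfrak h_F=FL_0=FL_+ .$$
The Killing form pairs $\mathfrak h_\theta$ perfectly with $\mathfrak h_{1-\theta}$. So the dual lattice of $L_0$ is $t^{-1}L_+$, and the Gram determinant of $L_0$ has valuation $c=\ell-\dim\mathfrak h^w$. For $\xi\in L_+$, we write $\bar\xi$ for its class in $L_+/tL_+=\mathfrak h$.

**Lemma 1.** *There is $w\in W$, unique up to conjugacy, such that every generic lift $\gamma$ is $G(\bar F)$-conjugate to some $\xi\in L_+$. This $\xi$, called a diagonal form of $\gamma$, is unique up to $Z$. In a family of generic lifts, any diagonal form of $\gamma_0$ extends to diagonal forms $\xi_u$ holomorphic in $(u,t^{1/r})$.*

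*Proof.* In such a family $\Delta(\gamma_u)$ is $t^\nu$ times a unit. Pull back the covering $\mathfrak h^{\rm reg}\to\mathfrak h^{\rm reg}/W$ to a small polydisc minus $\{t=0\}$. It becomes trivial after the substitution $t=\tau^r$. A section $\xi_u(\tau)$ is bounded, so it extends holomorphically to $\tau=0$. It vanishes there because $e$ is nilpotent.

Replacing $\tau$ by $\exp(2\pi i/r)\tau$ transforms $\xi_u$ by an element $w\in W$ independent of $u$. This says that $\xi_u\in L_+$. The other sections are the $\sigma\xi_u$ with $\sigma\in W$, and they give $\sigma w\sigma^{-1}$.

Finally, on the line joining two generic lifts with value $e$ at $0$, all but finitely many points are generic. So the class of $w$ does not depend on the lift. ∎

This is the Kazhdan–Lusztig class of $e$.

Let $\gamma$ be a generic lift with diagonal form $\xi$, and let $\mathfrak t$ be its centraliser in $\mathfrak g(F)$. Choose $g\in G(\bar F)$ with $\operatorname{Ad}(g)\xi=\gamma$. For basic invariants $P_1,\dots,P_\ell$, the gradients $\nabla P_i(\xi)$ and $\nabla P_i(\gamma)$ are $F$-bases of $\mathfrak h_F$ and $\mathfrak t$. So $\operatorname{Ad}(g)$ induces an isometry $\iota:\mathfrak h_F\to\mathfrak t$, independent of $g$.

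For $a,b\in\mathfrak h_F$ and a family of generic lifts through $\gamma$, we have, at $u=0$,
$$\langle\partial_u\xi_u,a\rangle=\langle\partial_u\gamma_u,\iota a\rangle,\tag{2}$$
$$\langle\dot a,b\rangle=\langle(\iota a)^{\cdot},\iota b\rangle.\tag{3}$$
For (2), differentiate $P_i(\xi_u)=P_i(\gamma_u)$. For (3), use $\langle[g^{-1}\dot g,a],b\rangle=0$.

**Lemma 2.** *One has $\iota(L_0)=\mathfrak t\cap\mathfrak g(\mathcal O)$.*

*Proof.* Elements of $\mathfrak g(\mathcal O)$ have eigenvalues of nonnegative valuation, which gives $\supset$. Conversely, let $y\in\mathfrak g$ and apply (2) to $\gamma_u=\gamma+uty$. Since $\partial_u\xi_u\in L_+$, we get $\langle ty,\iota a\rangle\in t\mathcal O$ for every $a\in L_0$. As $y$ is arbitrary, $\iota a\in\mathfrak g(\mathcal O)$. ∎

In the language of [Yu2], the standard lattice lies in the skeleton of the centraliser of $\gamma$. The lemma shows that
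$$\mathfrak a=\{(\iota a)(0)\mid a\in L_0\}$$
has dimension $\ell$. It is the limit of the Cartan subalgebras $\mathfrak g^{\gamma(t)}$. Such limits already appear in [Mo, §4], following Charbonnel.

Put $K=G(\mathbb C[[t]])$.

**Definition 1.** We say that $e$ *has property $(T)$* if any two generic lifts with a common diagonal form are $K$-conjugate.

## 2. Reminders on affine Springer fibres, indices and first reductions

Let $I\subset K$ be an Iwahori subgroup and $W_{\rm aff}$ the affine Weyl group. Put
$$\mathrm{Fl}=G(\mathbb C((t)))/I,\qquad \mathrm{Gr}=G(\mathbb C((t)))/K,\qquad\mathcal B=K/I .$$
For $x=gI$, let $\mathfrak u_x$ be the pronilpotent radical of $\operatorname{Ad}(g)\operatorname{Lie}I$. The affine Springer fibre of a lift $\gamma$ is $\mathrm{Fl}_\gamma=\{x\mid\gamma\in\mathfrak u_x\}$. It meets $\mathcal B$ in the Springer fibre $\mathcal B_{\gamma(0)}$, which has pure dimension
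$$d=(\dim\mathfrak g^e-\ell)/2 .$$
For a generic lift, Bezrukavnikov's formula [Be] reads $\dim\mathrm{Fl}_\gamma=(\nu-c)/2$.

Let $\mathrm{Fl}^k$ be the union of the $K$-translates of the Schubert cells of dimension at most $k$. It is projective, and $\mathrm{Fl}^0=\mathcal B$. Let $J_p=\mathfrak g(\mathcal O)/t^{p+1}\mathfrak g(\mathcal O)$. For $p\geq1$ so large that $t^{p+1}\mathfrak g(\mathcal O)\subset\mathfrak u_x$ for all $x\in\mathrm{Fl}^{k}$, put
$$\mathrm{St}^k=\{(\gamma,x,x')\in J_p\times\mathcal B\times\mathrm{Fl}^k\mid\gamma\in\mathfrak u_x\cap\mathfrak u_{x'}\}.$$

This variety is a finite union of pieces $\mathrm{St}_\sigma$, indexed by the relative position $\sigma\in W_{\rm aff}$ of $(x,x')$. Each piece is a vector bundle over a $K$-orbit of dimension $\dim\mathcal B+l(\sigma)$, with fibres of codimension $\dim\mathcal B+\ell+l(\sigma)$ in $J_p$. So every piece is irreducible of dimension $D=\dim J_p-\ell$. The jets of generic lifts form a smooth irreducible subvariety $Y_p\subset J_p$ of dimension $D-2d$.

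The next lemma is known ([KL2, §8], [Yu2, §6]). We include the short argument.

**Lemma 3.** *One has $\nu-c=2d$. Thus $\dim\mathrm{Fl}_\gamma=d$ for every generic lift.*

*Proof.* Over a dense open subset of $Y_p$, the fibre $\mathcal B_{\gamma(0)}\times(\mathrm{Fl}_\gamma\cap\mathrm{Fl}^k)$ of $\mathrm{St}^k$ has dimension at most $2d$. A lift with very general bounded coefficients satisfies this for all $k$. For that lift $\dim\mathrm{Fl}_\gamma=d$, and Bezrukavnikov's formula concludes. ∎

Put $M=\iota(L_0)$ and $M'=\mathfrak t^\perp\cap\mathfrak g(\mathcal O)$.

**Proposition 2.** *For every generic lift,*
$$tM'\subset[\gamma,\mathfrak g(\mathcal O)].\tag{4}$$
*If $\gamma(0)=e$, the stabiliser of $\lambda_\gamma$ in $\mathfrak g^e$ is $\mathfrak a$. In particular $\operatorname{ind}\mathfrak g^e=\ell$.*

*Proof.* We may assume $\gamma=e+ty+\cdots$. Consider the injections of free modules of equal rank
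$$M'\longrightarrow\mathfrak g(\mathcal O)/M\xrightarrow{\ \operatorname{ad}\gamma\ }M' .$$
The composite has determinant $\pm\Delta(\gamma)$. By Lemma 2, $M$ is a direct summand of the unimodular lattice $\mathfrak g(\mathcal O)$. So the colength of the first map is the valuation $c$ of the Gram determinant of $M$. The cokernel of the second map therefore has length $\nu-c=2d$. Its reduction modulo $t$ is $\mathfrak a^\perp/[e,\mathfrak g]$, which already has dimension $2d$. So $t$ kills this cokernel, which is (4).

Comparing coefficients of $t^0$ and $t^1$ in (4) gives $\mathfrak a^\perp\subset[y,\mathfrak g^e]+[e,\mathfrak g]$. The right side is the orthogonal of the stabiliser of $\lambda_\gamma$, so this stabiliser lies in $\mathfrak a$. Conversely, an element $a_0+ta_1+\cdots$ of $M$ satisfies
$$[e,a_0]=0,\qquad[e,a_1]+[y,a_0]=0,\tag{5}$$
so $a_0$ stabilises $\lambda_\gamma$. ∎

**Proposition 3.** *Let $\lambda\in\Omega$, with stabiliser $\mathfrak a$ in $\mathfrak g^e$. If $x\in\mathfrak n$ and $\lambda([\mathfrak a,x])=0$, then $x\in\mathfrak g^e$.*

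*Proof.* Write $\lambda=\lambda_\gamma$ with $\gamma=e+ty$. Since $[e,x]\in\mathfrak z\subset\mathfrak a$, there is $b\in L_0$ with $(\iota b)(0)=[e,x]$. Let $a\in L_0$ and $\iota a=a_0+ta_1+\cdots$. By (3) and (5),
$$\langle\dot a,b\rangle(0)=\langle a_1,[e,x]\rangle=\langle[y,a_0],x\rangle=\lambda([a_0,x])=0 .$$
Suppose $[e,x]\ne0$. Then $b\notin tL_0$, so the lowest term of $b$ is $t^\theta b'$ with $0\le\theta<1$. Choose $a'\in\mathfrak h_{1-\theta}$ with $\langle a',b'\rangle=1$, and take $a=t^{1-\theta}a'$. Then $\langle\dot a,b\rangle(0)=1-\theta\neq0$, a contradiction. ∎

**Corollary 1.** *Let $\mathfrak q$ be a subalgebra with $\mathfrak g^e\subset\mathfrak q\subset\mathfrak n$, and let $\varphi\in\mathfrak q^*$ restrict to $\lambda\in\Omega$. Then $\mathfrak q_\lambda=\mathfrak a$, $\mathfrak a\cdot\varphi=(\mathfrak q/\mathfrak g^e)^*$, and*
$$\dim\mathfrak q_\varphi=\operatorname{ind}\mathfrak q=\operatorname{ind}(\mathfrak q,\mathfrak g^e)=\ell-\dim\mathfrak q/\mathfrak g^e .$$

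*Proof.* Proposition 3 gives $\mathfrak q_\lambda=\mathfrak a$. It also shows that the map $\mathfrak a\to(\mathfrak q/\mathfrak g^e)^*$, $a\mapsto a\cdot\varphi$, has injective transpose, so it is onto. Its kernel is $\mathfrak q_\varphi$, because $\mathfrak q_\varphi\subset\mathfrak q_\lambda$. ∎

We recall two tools of birational invariant theory.

- *The no-name lemma* [CGR, §4]. Let a linear algebraic group $H$ act generically freely on an irreducible variety $X'$, and linearly on $V$. Then $\mathbb C(X')\otimes V^*$ has a $\mathbb C(X')$-basis of invariants. Hence $\mathbb C(X'\times V)^H$ is purely transcendental over $\mathbb C(X')^H$. The same holds with $V$ replaced by a hyperplane $\{\psi=1\}$, where $\psi$ is an invariant linear form: include $\psi$ in the basis.
- *Rosenlicht's cross-section theorem* [Ro]. The function field of a variety with a torus action is purely transcendental over the field of invariants.

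**Proposition 4.** *Theorem 2 implies Theorem 1.*

*Proof.* By Corollary 1, the fibres of $\mathfrak n^*\to X$ over $\Omega$ are tangent to the $N$-orbits. Hence $\mathbb C(\mathfrak n^*)^N=\mathbb C(X)^N$. By Proposition 2 and Corollary 1, the extension $\mathbb C(X)^{G^e}/\mathbb C(X)^N$ has transcendence degree $m$. It remains to see that it is purely transcendental.

The orbit $N^\circ e$ is open in $\mathfrak z$, so $N=N^\circ G^e$. By Proposition 1, $N$ then lies in the parabolic subgroup defined by $h$. It therefore preserves the sum $\mathfrak z'$ of the eigenspaces of $\operatorname{ad}h$ in $\mathfrak z$ with eigenvalue greater than $2$.

On $\mathfrak z/\mathfrak z'$ the group $N$ acts diagonally with an open orbit. So the kernel $N_1$ of this action contains $G^e$, and $N/N_1$ is a torus. The unipotent radical of $N$ has an open, hence closed, orbit through $e$ in $\mathbb A=e+\mathfrak z'$. Thus $\mathbb A=N_1/G^e$ and
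$$\mathbb C(X)^{G^e}=\mathbb C(X\times\mathbb A)^{N_1}.$$

Let $G'$ be the pointwise stabiliser of $\mathfrak z$. It is normal in $N$ and contains $(G^e)^\circ$. We claim that $H=(N_1)_\lambda$ lies in $G'$ for every $\lambda\in N\cdot\Omega$.

By Corollary 1, $\operatorname{Lie}H=(\mathfrak g^e)_\lambda$, which has dimension $\ell$. So $H$ acts on $\mathbb A$ through a finite group and fixes a point. After conjugating by $N_1$, we may assume $H\subset G^e$. Unipotent elements of $H$ lie in $H^\circ\subset G'$.

Let $s\in H$ be semisimple. Then $\mathfrak g^s$ is reductive of rank $\ell$ and contains $e$. Since $s$ fixes $\lambda$, the stabiliser in $(\mathfrak g^s)^e$ of the restriction of $\lambda$ is $((\mathfrak g^e)_\lambda)^s$. Proposition 2, applied to the derived algebra of $\mathfrak g^s$, shows that this stabiliser has dimension at least $\ell$. So $s$ fixes $(\mathfrak g^e)_\lambda\supset\mathfrak z$ pointwise. This proves the claim.

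Consequently $N_1/G'$ acts generically freely on a model of $\mathbb C(X)^{G'}$. By the no-name lemma, $\mathbb C(X\times\mathbb A)^{N_1}$ is purely transcendental over $\mathbb C(X)^{N_1}$. By Rosenlicht's theorem, the latter is purely transcendental over $\mathbb C(X)^N$. ∎

## 3. Proof of Theorem 2 assuming property $(T)$

**Lemma 4.** *Let $p\ge1$. Up to $Z$, the class of a diagonal form modulo $t^pL_+$ depends only on the $p$-jet of the generic lift. Locally on $Y_p$, this defines a holomorphic submersion to $L_+/t^pL_+$ whose fibres are open pieces of $K$-orbits.*

*Proof.* Let $\pi:\mathfrak g(F)\to\mathfrak h_F$ be the adjoint of $\iota$, so that (2) reads $\partial_u\xi_u=\pi(\partial_u\gamma_u)$. Since $\iota(L_0)$ is a direct summand of $\mathfrak g(\mathcal O)$, the lattice $\pi(\mathfrak g(\mathcal O))$ is dual to $L_0$. Thus
$$\pi(t^{j+1}\mathfrak g(\mathcal O))=t^jL_+\qquad(j\ge0).$$
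Two generic lifts with the same $p$-jet are joined by a line of generic lifts, along which $\xi$ is therefore constant modulo $t^pL_+$. Holomorphy follows from Lemma 1.

The tangent space of $Y_p$ is the image of $[\gamma,\mathfrak g(\mathcal O)]+t\mathfrak g(\mathcal O)$. The map $\pi$ kills the first summand and sends the second onto $L_+$, so we have a submersion.

Suppose $\delta\in t\mathfrak g(\mathcal O)$ and $\pi(\delta)\in t^pL_+$. Changing $\delta$ by an element of $t^{p+1}\mathfrak g(\mathcal O)$, we may assume $\pi(\delta)=0$, that is, $\delta\in tM'$. By (4), $\delta$ is tangent to the $K$-orbit. ∎

Two $1$-jets $e+ty$ and $e+ty'$ are $K$-conjugate exactly when their linear forms in $X$ are $G^e$-conjugate. So
$$\kappa(\lambda_\gamma)=Z\cdot\bar\xi$$
defines a $G^e$-invariant holomorphic map $\Omega\to\mathfrak h/Z$. It lifts locally to submersions into $\mathfrak h$.

For $\xi\in L_+$ we have $P(\xi)=(\operatorname{in}P)(\bar\xi)\,t^{v(P)}+\text{higher terms}$. Comparing with (1), first at a general point, gives
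$$\operatorname{ord}_eP=v(P|_{\mathfrak h}),\qquad{}^eP=(\operatorname{in}P)\circ\kappa.\tag{6}$$
In particular $\kappa(\Omega)\subset\mathfrak h^\circ/Z$, and a lift conjugate to $\xi\in L_+$ is generic exactly when $\bar\xi\in\mathfrak h^\circ$.

**Lemma 5.** *The polynomials $\operatorname{in}P$ generate the field $\mathbb C(\mathfrak h)^Z$.*

*Proof.* Extend $v$ and $\operatorname{in}$ to $\mathbb C(\mathfrak h)$ in the usual way. Suppose $\sigma\in W$ fixes the valuation $v$. Then it preserves the weight filtration of $\mathfrak h^*$. It also preserves a Hermitian inner product for which the eigenspaces of $w$ are orthogonal. So it preserves each eigenspace, and $\sigma\in Z$. Distinct $W$-conjugates of $v$ are inequivalent, because $W$ is finite.

Let $f\in\mathbb C[\mathfrak h]^Z$ be nonzero and homogeneous for the weights. By weak approximation there is $f_1\in\mathbb C(\mathfrak h)$ with
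$$v(f_1-f)>v(f),\qquad v(\sigma f_1)>v(f)\quad(\sigma\notin Z).$$
Then $\sum_{\sigma\in W}\sigma f_1$ is a quotient of two $W$-invariant polynomials, and its initial form is $|Z|f$. ∎

By Lemma 5 and (6), the holomorphic function $f\circ\kappa$ is rational for each $f\in\mathbb C[\mathfrak h]^Z$, hence regular on $\Omega$. So $\kappa$ is a morphism, and (6) determines it.

**Lemma 6.** *Let $\gamma$ be a generic lift with $\gamma(0)=e$ and diagonal form $\xi$. Let $\eta\in L_+$.*

1. *If $\eta\in tL_+$, then $\gamma'=\gamma+\iota\eta$ is a generic lift with diagonal form $\xi+\eta$, and $\lambda_{\gamma'}\in G^e\lambda_\gamma$.*
2. *There is a family of generic lifts $\gamma_u$ with $\gamma_0=\gamma$ and diagonal forms $\xi+u\eta$.*

*Proof.* (1) By Lemma 2, $\iota\eta\in t\mathfrak g(\mathcal O)$. For all $u\in\mathbb C$, the lift $\gamma+u\iota\eta$ is conjugate to $\xi+u\eta$, whose class in $\mathfrak h$ is $\bar\xi$. So these lifts are generic, and by Lemma 4 their $1$-jets stay in one $K$-orbit.

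(2) By Lemma 4 there is a family $\gamma+ty_u$, with $y_0=0$, whose diagonal forms $\xi_u$ are congruent to $\xi+u\eta$ modulo $tL_+$. Let $\iota_u$ be the corresponding isometries, and add the correction $\iota_u(\xi+u\eta-\xi_u)$.

Express this correction in the basis of gradients, whose Gram determinant is a constant multiple of the discriminant. This shows that its coordinates lie in $\mathbb C\{u,t\}[t^{-1}]$. By Lemma 2 it lies in $t\mathfrak g(\mathcal O)$ for each $u$, so it is holomorphic. It vanishes at $u=0$. ∎

**Proposition 5.** *If $e$ has property $(T)$, then Theorem 2 holds.*

*Proof.* Suppose $\kappa(\lambda)=\kappa(\lambda')$. By Lemma 6(1), after moving $\lambda'$ in its $G^e$-orbit, the two forms come from generic lifts with a common diagonal form. By $(T)$ they are $G^e$-conjugate. So the nonempty fibres of $\kappa$ are the orbits.

For surjectivity we use [Yu2, Theorem 1.11]. It concerns topologically nilpotent regular semisimple elements of type $w$ whose discriminant has the least possible valuation for that type. It asserts that each of them is conjugate to an element of $e+t\mathfrak g[[t]]$.

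Fix one isometry $\iota$. The theorem applies to $\iota\xi$ whenever $\xi\in L_+$ and $\bar\xi\in\mathfrak h^\circ$. Every point of $\mathrm{Gr}$ has a representative in $G(\mathbb C[t,t^{-1}])$, so we obtain a convergent lift with diagonal form $\xi$. Hence $\kappa$ is onto.

A surjective morphism from an irreducible variety to a normal variety whose fibres are orbits is a geometric quotient [PV, Theorem 4.2]. The remaining assertions follow from (6) and Lemma 5. ∎

## 4. Study of property $(T)$ and end of the proof of Theorems 1 and 2

We first state the results of Springer theory that we need. Homology is Borel–Moore homology with complex coefficients. For $\mathrm{Fl}_\gamma$ it means the direct limit of the groups $H_*(\mathrm{Fl}_\gamma\cap\mathrm{Fl}^k)$.

**(a) Lusztig's construction** ([Lu, §5], [Yu1, §2]). For $Q\subset J_p$ locally closed, let $\mathrm{St}^k|_Q$ be the part of $\mathrm{St}^k$ over $Q$. Forgetting $x$ is a base change of the Springer resolution of $\mathfrak g$. This gives an action of $W$ on $H_*(\mathrm{St}^k|_Q)$, which we call the *first action*.

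Let $s$ be a simple reflection of $W_{\rm aff}$. Projecting $x'$ to the partial flag variety of type $s$ is locally a base change of the Springer resolution of $\mathfrak{sl}_2$. The lines of type $s$ that meet $\mathrm{Fl}^k$ lie in $\mathrm{Fl}^{k+1}$. So we obtain an operator
$$s:H_*(\mathrm{St}^k|_Q)\to H_*(\mathrm{St}^{k+1}|_Q),$$
which commutes with the first action.

All these operators come by base change from endomorphisms of Springer sheaves. They therefore commute with direct image from closed subsets of $Q$ and with restriction to open subsets. For smooth $Q$, they also commute with Gysin restriction to a point. Over a point $\gamma$ they give Springer's action of $W$ on $H_*(\mathcal B_{\gamma(0)})$ and Lusztig's action of $W_{\rm aff}$ on $H_*(\mathrm{Fl}_\gamma)$. The latter extends the former and is compatible with conjugation of $\gamma$.

**(b) The Springer correspondence** ([KL1], [BM], [CG, Chapter 3]). The variety $\mathrm{St}^0$ is the Steinberg variety times an affine space. The space $H_{2D}(\mathrm{St}^0)$ is the regular representation of $W$, generated by $[\mathrm{St}_1]$. The $W$-module $E=H_{2d}(\mathcal B_e)^{G^e}$ is irreducible. The $E$-isotypic part of $H_{2D}(\mathrm{St}^0)$ consists of cycles supported over $\overline{G\cdot e}$.

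**(c) Yun's theorem** [Yu1, Theorem 1.3 of the arXiv version]. Let $T_\gamma$ be the centraliser of a generic lift $\gamma$ in $G(\mathbb C((t)))$, and let $\Lambda\subset W_{\rm aff}$ be the group of translations. Then $H_{2d}(\mathrm{Fl}_\gamma)$ has a finite filtration stable under $W_{\rm aff}$ and $T_\gamma$. On its quotients, $\mathbb C[\Lambda]^W$ acts through the map to $\mathbb C[\pi_0(T_\gamma)]$ induced by a group homomorphism $\Lambda\to\pi_0(T_\gamma)$.

Consider the coinvariants $V_\gamma=H_{2d}(\mathrm{Fl}_\gamma)_{T_\gamma}$. By Lemma 3, they have as a basis the $T_\gamma$-orbits of $d$-dimensional components of $\mathrm{Fl}_\gamma$. These are finite in number [KL2, §3]. By (c), every character of $\Lambda$ occurring in $V_\gamma$ agrees with the trivial character on $\mathbb C[\Lambda]^W$, so it is trivial. Hence
$$W_{\rm aff}\text{ acts on each composition factor of }V_\gamma\text{ through }W.\tag{7}$$

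For a generic lift $\gamma$, put
$$\Sigma_\gamma=\{gK\in\mathrm{Gr}\mid\operatorname{Ad}(g^{-1})\gamma\in G\cdot e+t\mathfrak g[[t]]\}.$$
This set contains the base point $o$. The fibre of $\mathrm{Fl}_\gamma\to\mathrm{Gr}$ over $z\in\Sigma_\gamma$ is a copy of $\mathcal B_e$. Let $\beta_z\in H_{2d}(\mathrm{Fl}_\gamma)$ be the sum of its components, and let $\beta\in E$ be the sum of the components of $\mathcal B_e$. Since $\dim\mathrm{Fl}_\gamma=d$, the set $\Sigma_\gamma$ meets every projective subvariety of $\mathrm{Gr}$ in a finite set.

**Proposition 6.** *Let $\Gamma\subset\mathrm{Gr}$ be a $K$-stable projective subvariety. There are $\omega\in\mathbb C[W_{\rm aff}]$, an integer $p$ and a $K$-stable dense open set $U_\Gamma\subset Y_p$ such that*
$$\omega\beta_o=\sum_{z\in\Sigma_\gamma\cap\Gamma}\beta_z$$
*for every generic lift $\gamma$ with jet in $U_\Gamma$.*

*Proof.* Choose $k_0$ such that $\mathrm{Fl}^{k_0}$ contains the preimage of $\Gamma$. The relative positions occurring in $\mathrm{St}^{k_0}$ have length at most $k=k_0+\dim\mathcal B$. Take $p$ large enough for $\mathrm{St}^k$ to be defined. The classes $[\overline{\mathrm{St}_\sigma}]$ form a basis of $H_{2D}(\mathrm{St}^k)$.

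*Step 1.* Suppose $l(\sigma)\le k$. We show that $[\overline{\mathrm{St}_\sigma}]$ is obtained from $[\mathrm{St}_1]$ by a linear combination of words of length at most $l(\sigma)$ in the simple reflections. The argument is the triangularity argument familiar from the finite case [KL1].

Write $\sigma=\sigma's>\sigma'$. The union of the pieces indexed by elements $\le\sigma$ is closed, and it is a full preimage under the projection of type $s$. So it supports $s[\overline{\mathrm{St}_{\sigma'}}]$. By induction, it suffices to show that $[\overline{\mathrm{St}_\sigma}]$ has nonzero coefficient in this class.

Restrict to the open part $\mathrm{St}_{\sigma'}\cup\mathrm{St}_\sigma$. For $(x,x')$ in position $\sigma'$, consider the reductive quotient of the parahoric algebra of type $s$ attached to $x'$. The space $\mathfrak u_x\cap\mathfrak u_{x'}$ maps onto the nilradical $\mathfrak u$ of a Borel subalgebra of this quotient, because the affine root $\sigma'\alpha_s$ is positive. Our open part is thus locally a smooth pull-back of the preimage $\mathfrak u\cup\mathbb P^1$ of $\mathfrak u$ in the Springer resolution of $\mathfrak{sl}_2$. The components $\mathfrak u$ and $\mathbb P^1$ correspond to $\sigma'$ and $\sigma$. By (b) for $\mathfrak{sl}_2$, $s[\mathfrak u]$ is not a multiple of $[\mathfrak u]$, as required.

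*Step 2.* The reduced variety $\{(\gamma,z)\in Y_p\times\Gamma\mid z\in\Sigma_\gamma\}$ has finite fibres over $Y_p$. Let $U_\Gamma$ be the largest open set over which it is finite étale. This set is dense and $K$-stable.

Consider the triples $(\gamma,x,x')\in\mathrm{St}^{k_0}|_{U_\Gamma}$ with $x'$ over $\Sigma_\gamma\cap\Gamma$. They form an analytically locally trivial fibration over $U_\Gamma$, with fibres of pure dimension $2d$. Its closure is therefore a $D$-dimensional cycle $\Theta$. By Step 1, $\Theta=\omega_1[\mathrm{St}_1]$ for a combination $\omega_1$ of words of length at most $k$.

*Step 3.* Apply the central idempotent $\varepsilon\in\mathbb C[W]$ of $E$ through the first action:
$$\varepsilon\Theta=\omega_1\bigl(\varepsilon[\mathrm{St}_1]\bigr).$$
The cycle $\Theta$ is supported over $\overline{Y_p}$, and so is $\varepsilon[\mathrm{St}_1]$ by (b). Direct image is injective on $D$-dimensional cycles, so the equality holds in $H_{2D}(\mathrm{St}^k|_{\overline{Y_p}})$.

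Restrict it to $U_\Gamma$, and then to a point $\gamma$ with $\gamma(0)=e$. Since $\varepsilon\beta=\beta$, we obtain
$$\beta\otimes\sum_{z\in\Sigma_\gamma\cap\Gamma}\beta_z=(1\otimes\omega_1)\,\vartheta\quad\text{in }H_{2d}(\mathcal B_e)\otimes H_{2d}(\mathrm{Fl}_\gamma).$$
Here $\vartheta\in H_{2d}(\mathcal B_e)^{\otimes2}$ is the restriction of $\varepsilon[\mathrm{St}_1]$. It comes from the finite Steinberg variety, so it is $G^e$-invariant and independent of $\gamma$.

Contract the first factor with a $G^e$-invariant linear form equal to $1$ on $\beta$. This gives $\sum\beta_z=\omega_1\beta'$, with $\beta'\in E$ independent of $\gamma$. As $E$ is irreducible, $\beta'=\omega_0\beta$ for some $\omega_0\in\mathbb C[W]$. Take $\omega=\omega_1\omega_0$. The case $\gamma(0)\ne e$ follows by conjugation. ∎

Fix an increasing sequence of such subvarieties $\Gamma$ exhausting $\mathrm{Gr}$. Call $\xi\in L_+$ *admissible* if every generic lift with diagonal form $\xi$ has its jets in all the $U_\Gamma$.

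**Proposition 7.** *Generic lifts with a common admissible diagonal form are $K$-conjugate.*

*Proof.* Let $\gamma$ be one of them. Tori over $F$ or $\mathbb C((t))$ have trivial $H^1$, so the other lifts have the form $\operatorname{Ad}(g^{-1})\gamma$ with $gK\in\Sigma_\gamma$. We must show that $T_\gamma$ is transitive on $\Sigma_\gamma$.

Each $z\in\Sigma_\gamma$ is $gK$ for some $g\in G(\mathbb C[t,t^{-1}])$. Proposition 6 applies to the generic lift $\operatorname{Ad}(g^{-1})\gamma$ and gives
$$\omega\beta_z=\sum_{z'\in\Sigma_\gamma\cap g\Gamma}\beta_{z'} .$$
Choose one $z$ in each $T_\gamma$-orbit. The images of the corresponding $\beta_z$ in $V_\gamma$ are nonzero and have disjoint supports. So they form a finite basis of an $\omega$-stable subspace $V'$. For $\Gamma$ large, all entries of the matrix $A$ of $\omega$ on $V'$ are positive integers.

Choose a primitive idempotent $\varepsilon_1\in\mathbb C[W]$ with $\varepsilon_1\beta=\beta$. It fixes every $\beta_z$, so $\varepsilon_1\omega\varepsilon_1$ also acts on $V'$ by $A$. The image of this element in $\mathbb C[W]$ lies in $\varepsilon_1\mathbb C[W]\varepsilon_1=\mathbb C\varepsilon_1$, say it is $\mu\varepsilon_1$. By (7), $\varepsilon_1\omega\varepsilon_1-\mu\varepsilon_1$ is nilpotent on $V_\gamma$. Hence $A-\mu$ is nilpotent.

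Taking the trace shows that $\mu$ is real. Then
$$0=\operatorname{tr}\bigl((A-\mu)^2\bigr)=\sum_i(A_{ii}-\mu)^2+\sum_{i\ne j}A_{ij}A_{ji},$$
which forces $A$ to have size one. ∎

**Proposition 8.** *Every nilpotent element has property $(T)$.*

*Proof.* Let $\gamma,\gamma'$ be generic lifts with diagonal form $\xi$. We may assume that both have value $e$ at $0$.

By Lemma 4, the diagonal forms of the jets in $Y_p\setminus U_\Gamma$ form a set of measure zero in $L_+/t^pL_+$. Choose the coefficients of $\eta\in L_+$ independently and uniformly in unit balls. For each $u\ne0$, the element $\xi+u\eta$ is then almost surely admissible. By Fubini's theorem, we can fix $\eta$ such that $\xi+u\eta$ is admissible for almost all $u$.

Lemma 6(2) gives families $\gamma_u,\gamma'_u$ through $\gamma,\gamma'$ with these diagonal forms. Put $\delta_u=\iota(\xi+u\eta)$, where $\iota$ is attached to $\gamma$. For small $u$, the centraliser of $\delta_u$ is the fixed torus $T_\gamma$.

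Let $R=\mathbb C\{u,t\}[t^{-1}]$. We claim that there are $g_u,g_u'\in G(R)$ with
$$\operatorname{Ad}(g_u)\gamma_u=\delta_u=\operatorname{Ad}(g'_u)\gamma'_u .$$
Since $\Delta(\delta_u)$ is a unit of $R$, each transporter is a torsor over $R$ under the centraliser torus of $\gamma$. Over the factorial ring $R'=R[t^{1/r}]$, this torus splits and the torsor is trivial. So the torsor is given by a Galois cohomology class for $R'/R$. Evaluation at $u=0$ maps $R'^\times$ onto $F[t^{1/r}]^\times$ with uniquely divisible kernel, hence is injective on these classes. Over $F$ they vanish, which proves the claim.

By Proposition 7, $g'_uK\in T_\gamma\, g_uK$ for almost all small $u$. Let $T^0$ be the parahoric subgroup of $T_\gamma$. It is connected, has countable index, and its Lie algebra is the completion of $\iota(L_0)$. By Lemma 2 applied to $\gamma_u$, it fixes $g_uK$.

So a single $\tau\in T_\gamma$ satisfies $g_u'^{-1}\tau g_u\in K$ for uncountably many $u$. This condition is the vanishing of polar coefficients that are holomorphic in $u$, so it also holds at $u=0$. The element $g_0'^{-1}\tau g_0\in K$ conjugates $\gamma$ to $\gamma'$. ∎

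Theorem 2 follows from Propositions 5 and 8, and Theorem 1 from Proposition 4.

## 5. Proof of Theorem 3 in the classical and exceptional cases

By Theorems 1 and 2, it suffices to prove the following statement, in which $w$ is arbitrary.

**Proposition 9.** *Let $w$ be an automorphism of a root system with Weyl group $W$, and let $Z$ be its centraliser in $W$. Then $\mathfrak h/Z$ is rational.*

*Proof.* By the no-name lemma, we may replace $\mathfrak h$ by any faithful $Z$-submodule. We argue by induction on the rank.

*First reduction.* Suppose the reflections in $Z$ generate a subgroup $Z_1\ne1$. Choose positive coroots for $Z_1$ and let $\rho$ be their sum. Then $Z=Z_1\rtimes Z_2$, where $Z_2$ is the stabiliser of $\rho$.

By Chevalley's theorem, $\mathfrak h/Z_1$ is a vector space on which $Z_2$ acts linearly. The quotient map $\mathfrak h\to\mathfrak h/Z_1$ is étale at the $Z_2$-fixed point $\rho$, so the two $Z_2$-modules are isomorphic. Hence $\mathfrak h/Z\simeq\mathfrak h/Z_2$.

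A reflection commutes with $w$ exactly when its coroot lies in $\ker(w-1)$ or $\ker(w+1)$. So $\rho=\rho_++\rho_-$ with $w\rho_\pm=\pm\rho_\pm$. The group $Z_2$ is the centraliser of $w$ in the proper parabolic subgroup fixing $\rho_+$ and $\rho_-$. This subgroup is normalised by $w$, and induction applies.

*Second reduction.* The problem splits as a product over the orbits of $w$ on the irreducible components. For an orbit of $k$ components, $Z$ acts faithfully on the first one, as the centraliser of $w^k$. We may thus assume that the root system is irreducible and that $Z$ contains no reflection.

*Type $A$.* Up to sign, $w$ is a permutation with at most one fixed point. For each cycle of length $k\ge2$, take an eigenvector supported on it with eigenvalue $\exp(2\pi i/k)$. These vectors span a faithful submodule on which $Z$ is a complex reflection group. The quotient is an affine space.

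*Types $B,C,D$, with $w$ a signed permutation.* After conjugating, we may assume that cycles of the same signed type have identical matrices. The centraliser of $w$ among signed permutations is
$$\tilde Z=\Bigl(\prod_bA_b\Bigr)\rtimes\mathfrak S .$$
Here $b$ runs over the cycles, $A_b$ is abelian and acts on the coordinates of $b$, and $\mathfrak S$ permutes the cycles of equal type. The group $Z$ is the kernel of a character $\prod\chi_b$, trivial on $\mathfrak S$, with $\chi_b^2=1$.

In eigencoordinates, the invariant field of $A_b$ is freely generated by Laurent monomials $y_{b,1},y_{b,2},\dots$. If $\chi_b\ne1$, the elementary divisor theorem lets us take $y_{b,1}=\mu_b^2$, with $\mu_b$ a Laurent monomial of weight $\chi_b$. Make the same choices for cycles of equal type.

By the no-name lemma, $\mathbb C(\mathfrak h)^{\tilde Z}$ has a free generating set that contains, for each type, the elementary symmetric functions of the $y_{b,1}$. If $Z\ne\tilde Z$, we obtain $\mathbb C(\mathfrak h)^Z$ by adjoining $\prod_{\chi_b\ne1}\mu_b$. This is a square root of a product of distinct free generators, so it can replace one of them.

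*The remaining cases.* The system is exceptional or of type $D_4$, so its rank is at most $8$. Let $V$ be the direct sum of the spaces $\ker(w-\exp(2\pi i/k))$, $k\ge3$, and of the smaller of the two spaces $\ker(w\mp1)$. Then $\dim V\le4$.

By Galois conjugation, an element of $Z$ that is trivial on $V$ is trivial on every eigenspace of $w$ except the omitted real one. By Steinberg's fixed point theorem, it is then a product of reflections with coroots in that eigenspace. Such reflections would lie in $Z$, so there are none. Thus $V$ is faithful.

Let $V_i$ be the nonzero summands of $V$. By Rosenlicht's theorem, $V/Z$ is birational to the product of $\bigl(\prod\mathbb P(V_i)\bigr)/Z$ and an affine space. The first factor is unirational. Unless $V$ is a single eigenspace of dimension $4$, it has dimension at most $2$, and it is rational by the theorems of Lüroth and Castelnuovo.

In the last case the type is $E_8$ and $w\in W$. The eigenvalue is not real. Otherwise $w$ would be a nontrivial involution, and $\ker(w+1)$ would contain a coroot. So $\mathfrak h=V\oplus\overline V$, and $V$ lies in no root hyperplane. By Springer's theorem on regular elements [Sp, Theorem 4.2], $Z$ acts on $V$ as a complex reflection group, and $V/Z$ is an affine space. ∎
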